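# The Goldberg–Seymour bound in O(n⁵m) time, and its extension to capacitated edge-colorings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We color the edges of a multigraph with n vertices and m edges using max{Δ+1, Γ} colors in time O(mn·min{n,Δ}⁴). The previous bound was O(n⁵m³). We also give an algorithm that is polynomial when multiplicities are written in binary. The same proof gives a Goldberg–Seymour theorem for arbitrary vertex capacities, which settles a conjecture of Aboulker, Aubian and Huang. The proof is self-contained and does not assume the Goldberg–Seymour theorem.

## 1. Introduction

Let G be a loopless multigraph with n vertices, m edges, maximum degree Δ and maximum multiplicity μ. For a vertex set X, let E(X) be the set of edges with both ends in X, and ∂X the set of edges with exactly one end in X. Let Γ be the maximum of ⌈2|E(X)|/(|X|−1)⌉ over sets X of odd size at least 3. A maximum over no sets is 0.

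**Previous results.** Goldberg and Seymour conjectured that χ′(G) ≤ max{Δ+1, Γ}.

- Chen, Jing and Zang [6] proved the conjecture, without a polynomial algorithm.
- Jing [9] gave a polynomial algorithm.
- Chen, Hao, Yu and Zang [4] gave the running time O(n⁵m³), the best explicit bound I know. Jing [9] reports an unresolved case in their argument.
- In time polynomial in n and log μ, Sanders and Steurer [12] obtained χ′ + √(9χ′/2) colors.

**Theorem 1.** A proper edge-coloring with max{Δ+1, Γ} colors can be found deterministically:

**(a)** in time O(mn·min{n,Δ}⁴), and in particular in time O(n⁵m);

**(b)** in time polynomial in n and log μ, when multiplicities are given in binary and the output is a list of matchings with multiplicities. Hence an explicit coloring can be found in time O(m+nᶜ) for an absolute constant c.

Part (a) improves the bound of [4] by a factor of at least m².

We also strengthen the coloring theorem itself. Let f assign a positive integer to each vertex, and write f(X) for the sum of f over X. An *f-coloring* uses each color at most f(v) times at each vertex v. Define

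$$D_f=\max_v\left\lceil\frac{d(v)+1}{f(v)}\right\rceil,\qquad 
\Gamma_f=\max_{|X|\ge3,\ f(X)\text{ odd}}\left\lceil\frac{2|E(X)|}{f(X)-1}\right\rceil .$$

Every f-coloring needs at least max{D_f−1, Γ_f} colors.

**Theorem 2.** Every loopless multigraph has an f-coloring with max{D_f, Γ_f} colors, and one can be found in polynomial time.

For f ≡ 1 this is the Goldberg–Seymour bound. For constant f it is the conjecture of Aboulker, Aubian and Huang [1] on defective edge-colorings, which Chen and Fiujlaali [3] recently proved under an odd-girth condition. Theorem 2 also implies the bound conjectured by Nakano, Nishizeki and Saito [11] (see also [8]). That bound has 1+max⌈d(v)/f(v)⌉, which is at least D_f, in place of D_f.

**Method and credit.** Earlier proofs maintain an extended Tashkinov tree, whose validity depends on which colors are missing at which vertices. We instead maintain an ear decomposition, like one of Edmonds' blossoms [7], in which every ear alternates between one fixed color and one other color. It depends on only two missing colors, so all other missing colors may be changed freely. We then induct on the number of ears.

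Several ingredients adapt earlier ideas. Extension along ears comes from [2, 9]. Lemma 4 is a version of the exit-path arguments of [4, 6, 9], and Lemma 5 adapts the iteration in [4, Lemma 3.2]. Section 4 follows Kierstead [10] and Tashkinov [13]. Reserving pairs of colors and releasing them in phases comes from [5, 6]. Multiplicity scaling is used in [12].

## 2. Tokens, chains and exits

In Sections 2–5, fix G, f and k with d(v) < k·f(v) for all v, and fix an edge e with ends x and y. A *coloring* means an f-coloring of G−e with k colors.

**Tokens.** Attach colored half-edges, called *tokens*, so that every vertex v has exactly f(v) items (edges or tokens) of each color. Every vertex has a token, and x and y each have at least two. For f ≡ 1, the tokens are the missing colors. Tokens keep their identity when they are recolored.

Let M(X) be the set of colors of the tokens at X. The set X is *elementary* if its tokens have distinct colors. A color is *closed on X* if no edge of ∂X has that color.

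Let τ, with 1 ≤ τ ≤ n, be an upper bound, valid in every coloring, on the size of a set whose vertices have pairwise disjoint sets M(v). Elementary sets have size at most τ.

**Growing.** Let x,y ∈ A and let Σ be a set of colors. To *grow A avoiding Σ*, repeatedly add a vertex joined to the current set X by an edge with color in M(X)∖Σ. That edge is the *growth edge* of the vertex. The successive sets, starting with A, are the *stages*.

The last stage, cl_Σ(A), is the smallest X ⊇ A on which every color of M(X)∖Σ is closed. We write cl(A) when Σ = ∅. A recoloring leaves X = cl_Σ(A) unchanged if it preserves the tokens at X and, for each color in M(X)∖Σ, the set of edges of that color meeting X.

**Chains.** For colors a ≠ b, an *(a,b)-chain* is a trail of items, alternately colored a and b, that begins and ends with two distinct tokens, its *ends*. *Swapping* a chain interchanges a and b on it, and gives another coloring. Trails are *disjoint* if they share no item.

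An *(a,b)-pairing* matches the a-items with the b-items at each vertex. It partitions these items into chains and closed trails. The transitions of any one chain extend to a pairing.

Tokens s and s′ of different colors a and b are *separated* if some (a,b)-chain contains exactly one of them. Extending that chain to a pairing shows that each of the two then lies on a chain not containing the other.

We use four simple facts.

**(F1)** Let s and s′ have colors a ≠ b. If an (a,b)-chain with an end other than s,s′ visits the vertex of s or of s′, then s and s′ are separated.

This is clear if the chain contains s or s′. Otherwise, cut the chain at the visited vertex and attach the token there to the appropriate half.

**(F2) Ears and exits.** Let α be closed on X, and fix an (α,η)-pairing. Follow the pairing outward from an η-edge of ∂X. If the trail returns to X, stop there and call it an *(α,η)-ear*. Otherwise it ends with a token outside X. Any alternating trail that starts with an edge of ∂X, stays outside X and ends with a token is called an *(α,η)-exit*.

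If X is elementary and α ∈ M(X), counting the α-items shows that f(X) is odd. Each η ∉ M(X) then occurs an odd number of times on ∂X, so an (α,η)-exit exists.

**(F3) Toggling.** If α and β are closed on X, we may *exchange them outside X*, that is, on all items with no end in X.

Suppose also that X is elementary, that η ∉ M(X), that P is an (α,η)-exit starting at u, and that s is a token of color β at u. Exchange α and β outside X, doing nothing if α = β. Now s followed by P is a (β,η)-chain, and we swap it. We call this *toggling P with s*. Among the items meeting X, only two change: s gets color η, and the first edge of P gets color β.

**(F4)** If {x,y} is not elementary, then e can be colored after at most one swap.

If x and y have tokens of a common color, give e that color. Otherwise, say x has two tokens of color a, and let s be a token at y, of color b. In an (a,b)-pairing, one of the two tokens at x lies on a chain not containing s. Swap that chain and give e color b.

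**Costs.** A *step* is an operation on two color classes (tracing a trail, testing whether it visits a set, swapping or exchanging), or bookkeeping on O(n) items. A *scan* is one of the following:

- growing a set until it is closed or first fails to be elementary;
- listing the token colors along a vertex sequence, up to the first repetition between vertices or within one;
- choosing colors from M(X) for an elementary X;
- searching all colors for ears and exits of an elementary set.

**Theorem 3.** Given a coloring of G−e, one can use O(τ⁵) steps and O(τ³) scans to find either an f-coloring of G with k colors, or a set Y with |Y| ≥ 3, f(Y) odd and |E(Y)| > k(f(Y)−1)/2.

## 3. Two lemmas on exits

**Lemma 4.** Let Σ ⊆ M(A), and let X = cl_Σ(A) be elementary. Let α ∈ M(X)∖Σ and η ∉ M(X). Let P and P′ be disjoint (α,η)-exits of X, starting at u and u′. Suppose the first stage U that contains u also contains u′. Let s be a token at u whose color is not in Σ.

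Then O(τ) steps and scans make cl_Σ(A) non-elementary. No item meeting A is recolored, except possibly s and the first edge of P.

*Proof.* Let β be the color of s, and toggle P with s. No growth edge of U has color β, so U is still a stage. Also Σ ⊆ M(A) still holds. Continue growing U to the new closure X′ = cl_Σ(A). We are done unless X′ is elementary, so assume it is.

Both P and P′ now alternate between β and η, and neither color is in Σ. The token s has color η, so η is closed on X′. If β ∈ M(X′), both trails lie inside X′. Their two end tokens and s would then be three tokens at X′ with only two colors. Hence β ∉ M(X′), and neither end token is at X′.

The parts of P and P′ after their last visits to X′ are therefore disjoint (η,β)-exits of X′. The first edge of P′ has color η, so the second vertex of P′ lies in X′. Thus the new exit on P′ starts outside U.

Repeat the argument for X′, taking u to be the later of the two new starting vertices. This vertex lies outside U ⊇ A, so none of its tokens has a color in Σ, and the next toggle changes no item meeting A. The stage U grows strictly in each round, so there are at most τ rounds. ∎

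In the next lemma and in Section 5, s_x and s_y are fixed tokens at x and y. Their colors are γ and ω.

**Lemma 5.** Let x,y ∈ Y, and let Z = cl(Y) be elementary. Let δ ∉ M(Z), and let O be a trail with both end vertices in Y whose edges have colors γ and δ. Let α ∈ M(Z)∖{γ}. Suppose that an (α,γ)-chain or (α,δ)-chain R visits a vertex of O but no vertex of Z.

Then O(τ) steps and scans make cl(Y) non-elementary, without recoloring s_x, s_y or any edge of E(Y).

*Proof.* Exchanging α and ω outside Z does not affect O, so assume α = ω. Let K be the set of items of O and R, and let p,p′ be the ends of R. The set K stays fixed while its colors change. It has the following property.

> (∗) For every X ⊇ Y, the number of edges of K in ∂X plus the number of tokens p,p′ at X is at least 2.

Indeed, if R visits X, split it at one such visit. Each half either has its end at X or contains an edge of ∂X. If R does not visit X, then O leaves X and returns.

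We proceed in rounds. At the start of each round the following hold.

1. X = cl(Y) is elementary, and p,p′ are not at X.
2. P is an (ε,η)-exit of X, where ε ∈ M(X) and η ∉ M(X). It starts at a vertex u, which has a token s ∉ {s_x,s_y} of color β.
3. U ⊆ X contains u and is grown from Y without using color β.
4. For some ε′ ∈ M(U)∖{β}, all colors on K lie in (M(U)∖{β,ε′}) ∪ {η}.

For the first round, take an (ω,δ)-exit, which exists by (F2), and any permitted token s. Let U be the first stage containing u. Let ε′ be the color of a token at {x,y} other than s, s_x and s_y. The colors on K lie in {γ,ω,δ}, so condition 4 holds.

*The recoloring.* Toggle P with s. The set U is still grown from Y. All colors on K now lie in M(U) ∪ {β}, and ε′ does not occur on K.

Exactly one edge of ∂X has color β, and ε′ is closed on X. So that edge starts an (ε′,β)-exit Q. Exchange ε′ and β on all items that neither meet X nor lie on Q. This gives a coloring, because Q uses equally many items of the two colors at each vertex outside X.

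Since ε′ did not occur on K, **every β-colored item of K now lies on Q**. All other colors on K lie in M(U).

*The next round.* Grow U to the new closure X′ = cl(Y). We are done unless X′ is elementary, so assume it is.

Suppose β ∈ M(X′). Then no edge of K lies in ∂X′, so p and p′ are at X′ by (∗). Neither is at U, so both must have color β, a contradiction. Hence β ∉ M(X′). It follows that none of p, p′ and the end token of Q is at X′.

By (∗), two edges of K lie in ∂X′. They have color β, so both lie on Q. Thus Q visits X′ after its starting vertex, and its last visit is at a vertex u′ ∉ X. The rest of Q is an (ε′,β)-exit of X′.

The vertex u′ has no token of color γ, so a γ-edge joins it to another vertex u″. As γ is closed on both X and X′, we have u″ ∈ X′∖X. Let U′ be the first stage containing u′, together with u″.

Conditions 1–4 now hold for X′, U′ and the new exit. Take the new s to be a token at u′, and the new ε′ to be the color of a token at u″. These two colors are distinct and lie outside M(U), as condition 4 requires. Since U′ properly contains U, there are at most τ rounds. ∎

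## 4. Moving a conflict inward

A *stray path* for a set T is a path from a vertex of T to a vertex z ∉ T, together with a token at z, such that:

- only the first vertex of the path lies in T;
- the edges and the token use at most two colors in total, all in M(T).

We call T *faulty* if it is not elementary or has a stray path.

**(F5)** A chain with both colors in M(S) that visits S and has an end outside S contains a stray path for S. In particular, if S is elementary and two of its tokens are separated, then S has a stray path.

**Lemma 6.** Let S ⊆ T with S elementary. Let Σ ⊆ M(S), and let Π be a set of colors with |Σ| ≥ 2|Π|+2. Call a chain *mild* if one of the following holds:

- **(a)** it visits no vertex of T;
- **(b)** neither of its colors lies in M(S) ∪ Π;
- **(c)** one of its colors lies in Σ, and it has no end at S.

Suppose T is not elementary, or has a stray path that is not a stray path for S. Then, by swapping only mild chains, we can reach a coloring in which

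- **(i)** two tokens at S are separated, or
- **(ii)** a token at T∖S has its color in M(S).

This takes O(τ²) steps and O(1) scans.

*Proof.* Call the colors in Σ *hubs*. Mild swaps never recolor a token at S.

We can *finish* as soon as a hub-colored token s at S is separated from a token s′ at T. If s′ is at S, then (i) holds. Otherwise, unless (ii) already holds, a chain containing s′ but not s is mild, and swapping it gives (ii).

Suppose T is not elementary and (ii) fails. Then two tokens at T∖S share a color outside M(S). In a pairing of that color with a hub, one of them is separated from the token of that hub at S, and we finish. So assume T is elementary.

**Tails.** Let the given stray path start at v₀ and use colors in {a,b}. Fix a token s₀ at v₀, of color β₀. The set {a,b,β₀} contains at most two hubs, since otherwise v₀ ∈ S and the path is stray for S.

Choose a two-element set H₀ ⊆ Σ containing these hubs. Choose pairwise disjoint two-element sets H(π) ⊆ Σ∖H₀ for π ∈ Π, and put H(π) = ∅ for π ∉ Π. Let C₀ be M(T) with all the sets H(π) removed. Then C₀ contains H₀, a, b and β₀.

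A *tail* consists of a path v₀v₁…v_t, with t ≥ 1 and v₁,…,v_t ∉ T, and a token s_i at each v_i. Write g_i for its edge from v_{i−1} to v_i. We require:

- **(T1)** The colors β₁,…,β_{t−1} of s₁,…,s_{t−1} are distinct and lie outside M(T).
- **(T2)** The color of s_t lies in M(T) ∪ {β₁,…,β_{t−1}}.
- **(T3)** The color of g_i lies in C_{i−1}, where C_i = C_{i−1} ∪ {β_i} ∪ H(β_i).
- **(T4)** For 1 ≤ i < t, the edge g_{i+1} does not have color β_i.

Consequently, for 1 ≤ i < t, the color β_i is absent from g₁,…,g_{i+1}, and the colors of H(β_i) are absent from g₁,…,g_i.

To get a first tail, stop the stray path at its first vertex outside T that repeats a token color of T or of an earlier vertex. Choose the tokens s_i to exhibit that repetition. Then t ≤ τ. We show that O(t) steps either finish or give a shorter tail.

**Moves.** Each color in M(T) ∪ {β₁,…,β_{t−1}} has one *reference token*, namely its token at T or the corresponding s_i. To *move* s_t from its color c to a color c′ is to swap a (c,c′)-chain starting at s_t. If c = c′, we do nothing. We use two types of move.

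- *Type 1.* Both colors lie in M(T), and at least one is a hub.
- *Type 2.* The colors are α and β_j, where 1 ≤ j < t and α is absent from g₁,…,g_j. Moreover, either α is a hub, or j ≥ 2, α = β_{j−1} and neither color is in Π.

Suppose the chain visits the vertex of one of its two reference tokens. By (F1) these tokens are separated, and we abandon the move. For type 1, we finish. For type 2, we swap a chain containing s_j but not the reference token of α. This chain is mild, and the swap changes neither g₁,…,g_j nor any other reference token. Now s_j has color α, so v₀…v_j is a shorter tail.

We may therefore assume that each move avoids the vertices of its two reference tokens. It is then mild, and it preserves all reference tokens and (T4). It also preserves (T3) if both colors are absent from the tail's edges, or if

> (†) for some l ≥ 0, both colors lie in C_l and are absent from g₁,…,g_l.

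**Preparation.** If the color of s_t lies in C₀, make three moves: to a hub in H₀, then to β₀, and then to a hub in H₀ different from the current color of g₁. These moves have type 1 and satisfy (†) with l = 0. The last one avoids v₀, so it does not change g₁.

In every case, the color of s_t is now either some β_j with j ≥ 1, or a hub h absent from g₁.

**The case t = 1.** Here s₁ has a hub color h, and g₁ has a color c ≠ h. Move s₁ to c along a chain that begins with s₁,g₁. Now g₁ has color h. This chain visited v₀, so h ≠ β₀.

Move s₁ to a hub other than h, and then to β₀. Neither move changes g₁. Now s₀,g₁,s₁ is a chain that separates s₀ from the reference token of h, and we finish.

**The case t ≥ 2.** If s_t has a hub color h, make one move of type 2:

- If h ∈ H₀, move to β₁. Here (†) holds with l = 1.
- If h ∈ H(β_j) for some 1 ≤ j < t, move to β_j. Here (†) holds with l = j.
- Otherwise h ∉ C_{t−1}. Move to β_{t−1}. Both colors are absent from the tail's edges.

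Now s_t has a color β_i with i ≥ 1. While i < t−1, advance its color to β_{i+1} as follows.

- If neither β_i nor β_{i+1} is in Π, move directly.
- Otherwise choose h ∈ H(β_i) ∪ H(β_{i+1}) different from the color of g_{i+1}. Move to h and then to β_{i+1}.

All colors involved lie in C_{i+1} and are absent from g₁,…,g_{i+1}. So these moves have type 2 and satisfy (†).

Finally, s_{t−1} and s_t both have color β_{t−1}. By (T3) and (T4), the edge g_t has a color c ∈ M(T) ∪ {β₁,…,β_{t−2}}. The chain s_{t−1},g_t,s_t avoids T. Swapping it gives s_{t−1} the color c, so v₀…v_{t−1} is a shorter tail. ∎

**Corollary 7.** Let S, Σ and Π be as in Lemma 6. Let T = S ∪ {u} be faulty, where u ∉ S is joined to S by an edge with color in M(S)∖Σ. Then O(τ²) steps and O(1) scans produce a stray path for S. Every chain swapped in the process satisfies one of the following:

1. It avoids S.
2. Both its colors lie outside M(S) ∪ Π.
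3. It has no end at S, and its colors are some α ∈ Σ and some η ∉ M(S).

In particular, the tokens at S keep their colors, as do the edges meeting S with colors in M(S)∖Σ.

*Proof.* Unless we already have a stray path for S, run Lemma 6. If a mild chain with both colors in M(S) visits S, stop and use (F5). Every other mild chain is of a listed kind. Outcome (i) gives a stray path by (F5). In outcome (ii), the edge joining u to S is a stray path. ∎

The next statement is Tashkinov's theorem, extended to f-colorings.

**Proposition 8.** If cl({x,y}) is not elementary, then O(τ³) steps and O(τ) scans give an f-coloring of G with k colors.

*Proof.* By (F4), assume {x,y} is elementary. Let T be the first non-elementary stage and S the preceding stage. Then |M(S)| ≥ |S|+2, while T has |S|−1 growth edges. Choose two colors of M(S) that appear on no growth edge, and let them form Σ.

Corollary 7, with Π = ∅, gives S a stray path and keeps it an elementary stage. Repeat with S in place of T, until {x,y} has a stray path.

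By symmetry, this path starts at y. Apply Lemma 6 with S = {x}, T = {x,y}, Π = ∅ and Σ consisting of two colors of M(x). In outcome (ii), {x,y} is not elementary. In outcome (i), one more swap makes it non-elementary. Now apply (F4). ∎

## 5. Proof of Theorem 3

### Building the ears

By (F4), assume {x,y} is elementary. Fix s_x and s_y, with colors γ and ω. We build subgraphs B₀ ⊂ B₁ ⊂ ⋯, with vertex sets Y₀ ⊂ Y₁ ⊂ ⋯ on which γ is closed.

Let B₀ be the union of the components containing x or y in the subgraph of γ- and ω-edges. Then |Y₀| ≥ 3. Otherwise, counting γ-edges would give f(x)−1 = f(y), and counting ω-edges would give f(y)−1 = f(x).

While Y_{i−1} is elementary, apply (F2) to the pair (γ,δ) for each δ ≠ γ. If this finds a (γ,δ_i)-ear O_i, form B_i by adding O_i and all components of the γ-subgraph that meet it. Otherwise stop. Each ear contains a γ-edge with both ends outside Y_{i−1}, so

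$$|Y_i|\ge 2i+3. \tag{1}$$

Let B_r be the last subgraph built. Then r ≤ τ.

A later coloring *respects* a subgraph if the edges of that subgraph, and the tokens s_x and s_y, have their present colors. A coloring that respects B₀ satisfies cl(Y₀) = cl({x,y}). For i ≥ 1, a coloring that respects B_i satisfies

$$\mathrm{cl}(Y_i)=\mathrm{cl}(Y_{i-1}\cup V(O_i)). \tag{2}$$

Suppose cl(Y_r) is elementary. No ear was found, so for each δ the δ-edges of ∂Y_r start pairwise disjoint (γ,δ)-exits. If there is such an edge, then δ ∉ M(Y_r). Otherwise its exit would lie in cl(Y_r) and end with a second token of color γ or δ. Hence cl(Y_r) = Y_r, and f(Y_r) is odd by (F2). There are two cases.

- **No color occurs twice on ∂Y_r.** Then each color has at most one token or boundary edge at Y_r, so it occurs (f(Y_r)−1)/2 times inside Y_r. Counting e as well, Y_r is the set required by Theorem 3.
- **Some color occurs twice on ∂Y_r.** Apply Lemma 4 with A = Y_r, Σ = ∅ and s ∉ {s_x,s_y}. The new coloring respects B_r, and cl(Y_r) is not elementary.

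So we may assume that the coloring respects B_r and that cl(Y_r) is not elementary. Theorem 3 follows by applying the next proposition for i = r,…,1, and then Proposition 8.

### Removing one ear

**Proposition 9.** Let i ≥ 1. Suppose the coloring respects B_i and cl(Y_i) is not elementary. Then O(τ⁴) steps and O(τ²) scans give a coloring that respects B_{i−1} and in which cl(Y_{i−1}) is not elementary.

*Proof.* Call such a coloring the *goal*. Put Y = Y_{i−1}, O = O_i, Z = cl(Y) and Π = {δ₁,…,δ_i}. We may assume Z is elementary. Then δ_i ∉ M(Z) and V(O) ⊄ Z, since otherwise (2) would give cl(Y_i) = Z.

**Towers.** Given sets of colors Σ₁,Σ₂,…, define

$$W_0=Z,\qquad A_1=Z\cup V(O),\qquad W_j=\mathrm{cl}_{\Sigma_j}(A_j),\qquad A_{j+1}=W_j\quad(j\ge1).$$

A *tower of height q ≥ 1* consists of a coloring respecting B_{i−1} ∪ O, sets Σ₁,…,Σ_q, and a vertex set T, such that:

- W₀,…,W_{q−1} are elementary;
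- Σ_j ⊆ M(W_{j−1})∖{γ} and |Σ_j| = 2i+2, for 1 ≤ j ≤ q;
- T is a faulty stage in growing A_q avoiding Σ_q, and all earlier stages are elementary.

Note that |Σ_j| ≥ 2|Π|+2, and that γ is closed on every W_j.

A tower exists. By (1), |M(Z)| ≥ |Y|+2 ≥ 2i+3, so we can choose Σ₁. Suppose W_j is elementary for some j ≥ 1. Then it does not contain cl(Y_i), so by (2) some color of Σ_j is not closed on it. As W_j properly contains Z, we have |M(W_j)| ≥ 2i+4. Choose Σ_{j+1} avoiding that color and γ. Then W_{j+1} properly contains W_j.

Hence some W_q with q ≤ τ+1 is not elementary. Take the first such q, and let T be its first non-elementary stage.

A swap is *safe up to W_j* if the new coloring respects B_{i−1} ∪ O and leaves W₀,…,W_j and their tokens unchanged.

**Claim.** In a tower of height q, let 0 ≤ j < q and α ∈ M(W_j)∖{γ}. Let R be an (α,η)-chain with no end at W_j, where η ∉ M(W_j) if j ≥ 1. Then either swapping R is safe up to W_j, or O(τ) steps and scans lead to the goal or to a tower of height at most j.

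*Proof of the claim.* We use induction on j.

Let j = 0. If R visits Z, then η ∉ M(Z), and R contains two disjoint (α,η)-exits of Z. Lemma 4, with A = Y, Σ = ∅ and s ∉ {s_x,s_y}, gives the goal. If R avoids Z but contains an edge of O, then η ∈ {γ,δ_i}, and Lemma 5 gives the goal. Otherwise the swap is safe.

Let j ≥ 1 and α ∈ Σ_j. Apply the claim for j−1. If the swap is safe up to W_{j−1}, it is also safe up to W_j, because it changes no token at W_j and involves no color of M(W_j)∖Σ_j.

Let j ≥ 1 and α ∉ Σ_j, so that α is closed on W_j. If R avoids W_j, the swap is safe. Otherwise R contains two disjoint (α,η)-exits of W_j. Exchange α and γ outside W_j. Let h be least such that both exits start in W_h. They are now (γ,η)-exits of W_h.

If h = 0, Lemma 4 gives the goal as above. If h ≥ 1, apply Lemma 4 with A = A_h and Σ = Σ_h. Take u to be the later starting vertex. If both starting vertices lie in A_h, then h = 1, and we take u to be one outside Z.

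In either case u ∉ W_{h−1}, so its tokens have colors outside Σ_h. The recoloring changes no item meeting W_{h−1} and no edge of O, and it makes W_h non-elementary. This gives a tower of height h, proving the claim.

Deciding which alternative of the claim holds takes O(1) steps.

**Reducing a tower.** We now either reach the goal or decrease (q,|T|) lexicographically.

*Case 1: T = A_q and q ≥ 2.* Then T = W_{q−1} is a faulty stage in growing A_{q−1} avoiding Σ_{q−1}. This gives a tower of height q−1.

*Case 2: T ≠ A_q.* Let S be the preceding stage, and run Corollary 7 with Σ_q and Π.

Swaps of its first two kinds are safe up to W_{q−1}. Indeed, S contains A_q, and all colors on B_{i−1} ∪ O lie in {γ,ω} ∪ Π. Before each swap of the third kind, apply the claim with j = q−1. Either the swap is safe, or we stop with the goal or a lower tower.

If the run completes, S is still a stage and has a stray path. Replace T by S.

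*Case 3: q = 1 and T = A₁.* The set Z has no stray path, since every color of M(Z) is closed on it. So we can run Lemma 6 with S = Z, Σ₁ and Π. Mild swaps of kinds (a) and (b) are safe up to W₀. Before each swap of kind (c), apply the claim with j = 0.

Suppose the run completes. Outcome (i) is impossible by (F5). So some token at V(O)∖Z has a color in M(Z). Let α be that color, or let α = ω if that color is γ. An (α,γ)-chain starting at this token visits O. It avoids Z, because both its colors are closed on Z. Lemma 5 now gives the goal.

**Cost.** There are O(τ) heights and O(τ) stages at each height. So Lemma 6 is run O(τ²) times, at a cost of O(τ²) steps and O(1) scans each. Every use of Lemma 4 or Lemma 5 lowers the height or reaches the goal, so there are O(τ) such uses. The total is O(τ⁴) steps and O(τ²) scans. ∎

This completes the proof of Theorem 3.

## 6. Proofs of the main theorems

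### Proof of Theorem 2

Start with k = D_f and no edges, and insert the edges one at a time using Theorem 3. Its hypothesis d(v) < k·f(v) holds throughout.

If Theorem 3 returns a set Y, then Γ_f > k. In that case, increase k by one and give the new edge the new color. Thus k never exceeds max{D_f, Γ_f}.

For the running time, first replace f by min{f, 2m}. This does not change max{D_f, Γ_f}, since every term affected is at most 1. There are then polynomially many tokens, so every step and scan takes polynomial time. ∎

### Proof of Theorem 1(a)

Let f ≡ 1, κ = max{Δ+1, Γ} and ρ = min{n,Δ}. We use the same insertion algorithm, in which k ≤ κ ≤ m+1.

**One insertion.** Store a table giving the edge of each color at each vertex. It takes O(nm) time to create. Two color classes contain at most n edges in total, so a step takes O(n) time.

An elementary set X satisfies k|X| ≤ 2m+k, as one sees by counting its items. Tracing ears and exits in all colors takes time proportional to the total size of the color classes. Hence a scan takes O(n+m) time. By Theorem 3, one insertion costs

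$$O(n\tau^5+m\tau^3). \tag{3}$$

**The case m ≤ n³.** Repeatedly delete an edge at a vertex of maximum degree, and then insert the edges in the reverse order. At most 2m/d edges are deleted while the maximum degree equals d.

When such an edge is inserted, every vertex has at least k−d tokens, of distinct colors. Put s = Δ+1−d. Since k ≥ Δ+1, we have k/(k−d) ≤ (Δ+1)/s. So we may take

$$\tau=\tau_s=\min\{n,(\Delta+1)/s\}.$$

For d ≤ Δ/2 this is at most 2. Each d > Δ/2 accounts for at most 4m/Δ insertions. For a fixed exponent a ≥ 2, splitting the sum at s = (Δ+1)/n gives

$$\sum_{s=1}^{\Delta}\tau_s^{\,a}=O(\Delta\rho^{\,a-1}).$$

By (3), the total time is O(mnρ⁴+m²ρ²). Since m ≤ n³ and m ≤ nΔ, we have m ≤ nρ². So the total is O(mnρ⁴).

**The case m > n³.** Here ρ = n. Form G′ by halving every multiplicity and rounding down, and let κ′ be the value of κ for G′. Then

$$\Delta(G')+1\le\lfloor(\kappa-1)/2\rfloor+1=\lceil\kappa/2\rceil,\qquad \Gamma(G')\le\lceil\kappa/2\rceil .$$

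Hence 2κ′−1 ≤ κ.

Color G′ recursively, duplicate every color class, and discard one class. This colors all but at most n² edges of G. Enlarge the palette to max{2κ′−1, Δ+1} ≤ κ colors, and insert the remaining edges.

By (3) with τ = n, these insertions cost O(n⁸+n⁵m) = O(n⁵m). Since G′ has at most m/2 edges, the whole recursion costs O(n⁵m). ∎

### Proof of Theorem 1(b)

Continue the halving recursion down to the edgeless graph. There are O(1+log μ) levels, with at most n² insertions at each.

Represent a coloring as a list of matchings on the vertex set, each with a binary count of the colors that use it. Duplicating the color classes just doubles the counts.

During an insertion, split a color off as its own list entry whenever the algorithm first selects it individually, for example for a swap, a growth edge or a set Σ. By Theorem 3, each insertion selects only polynomially many colors in n. The colors remaining in one entry are missing at the same vertices and join the same pairs of vertices, so a scan can process them together.

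Each insertion therefore takes time polynomial in n, log μ and the list length, and it lengthens the list by at most a polynomial in n. The total time is polynomial in n and log μ.

Converting an explicit input to this representation, and expanding the output, takes O(m+n²) additional time. Since μ ≤ m, any fixed polynomial in n and log μ is O(m+nᶜ) for some constant c. ∎
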